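\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\begin{document}

\title[Type III singularities of the K\"ahler-Ricci flow]{On infinite time Type III singularities of the K\"ahler-Ricci flow on compact K\"ahler manifolds}
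\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an immortal K\"ahler-Ricci flow on a compact K\"ahler manifold $M$ is of Type III if and only if $K_M$ is semiample and the Iitaka fibration of $M$ is, locally on the base, a free finite quotient of a smooth family of complex tori. This completes the classification of infinite time singularity types begun by Tosatti and Zhang. Neither projectivity nor abundance is assumed, as the fibration is built from the flow itself. For semiample $K_M$, we then prove a gap theorem on each fibre: the maximum of the curvature over the fibre is either $O(t^{-1})$ or bounded away from zero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $(M,\,\omega_0)$ be a compact connected K\"ahler manifold of complex dimension $n$. The \emph{K\"ahler-Ricci flow} starting at $\omega_0$ is the solution of
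\begin{equation}\label{flow}
\partial_t\omega(t)=-\rho(t),\qquad\omega(0)=\omega_0,
\end{equation}
where $\rho(t)$ is the Ricci form of $\omega(t)$. It is \emph{immortal}, meaning that it exists for all $t\geq0$, precisely when the canonical bundle $K_M$ is nef \cite{TiZ}. Write $g(t)$ for the associated metrics. In the terminology of \cite{Ham}, an immortal flow is of \emph{Type III} if
$$\sup_{M\times[0,\,\infty)}t\,|\Rm(g(t))|_{g(t)}<\infty,$$
and of \emph{Type IIb} otherwise. The type depends only on the complex manifold $M$ \cite{WZ}. Our aim is to determine which manifolds give which type.

This problem was taken up by Tosatti and Zhang \cite{TZ} for semiample $K_M$. In that case, the sections of a suitable power of $K_M$ define the \emph{Iitaka fibration} $f:M\to Y$, a holomorphic map with connected fibres onto a normal projective variety. They proved that the flow is of Type IIb if the general fibre is not finitely covered by a torus or if some fibre contains a rational curve. Building on \cite{GTZ,FZ15,HT}, they also proved that it is of Type III if the general fibre is finitely covered by a torus and there are no singular fibres. This left open the case of torus quotients with singular fibres, which they settled only for $n=2$. Further partial results appear in \cite{Zha18,FZ20}.

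The closest work to ours is that of Y.~Zhang \cite{Zha26}, who very recently settled the remaining case when $M$ is \emph{projective} and $K_M$ is \emph{semiample}. A recent preprint \cite{OAI} gives a proof of the abundance conjecture for projective varieties, which would make the second hypothesis a consequence of the first. Here we solve the problem for all compact K\"ahler manifolds. We use neither of these two works, nor any result from the minimal model program.

\subsection{Main results}

The fibrations that occur are the following.

\begin{definition}\label{seifert}
Let $f:M\to Y$ be a holomorphic map with connected fibres onto a normal complex space. We say that $f$ is \emph{Seifert at $y\in Y$} if there exist a neighbourhood $U$ of $y$, a finite \'etale Galois cover $M'\to f^{-1}(U)$ with group $\Gamma$, a ball $B$ on which $\Gamma$ acts linearly, and a $\Gamma$-equivariant proper holomorphic submersion $p:M'\to B$ whose fibres are complex tori, such that $p$ induces $f$ through an isomorphism $(B/\Gamma,\,0)\cong(U,\,y)$. If this holds for all $y$, then $f$ is a \emph{Seifert torus fibration}.
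\end{definition}

\begin{mtheorem}[Holomorphic classification]\label{thmA}
An immortal K\"ahler-Ricci flow on a compact K\"ahler manifold $M$ is of Type III if and only if $K_M$ is semiample and the Iitaka fibration of $M$ is a Seifert torus fibration.
\end{mtheorem}

Tori and balls of dimension zero are allowed, so the theorem includes manifolds with ample canonical bundle and free quotients of tori. For an elliptic surface, the condition says that every singular fibre is a multiple of a smooth curve, in agreement with \cite{TZ}.

The proof adapts an idea of Cifarelli, Conlon, and Deruelle \cite{CCD}, who studied finite time Type I singularities on surfaces. They find a fibration by holomorphic spheres in a Cheeger-Gromov limit and carry it back to the original manifold. They then spread it over that manifold by compactness, which is available because the area of a holomorphic curve is cohomological. We follow the same plan at infinite time, with tori in place of spheres. Two new difficulties arise. The limits are collapsed and have not been classified. Moreover, a complex torus with trivial normal bundle need not survive a perturbation of the complex structure, so the implicit function theorem used in \cite{CCD} does not apply.

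We proceed as follows. Let $\nu$ be the numerical dimension of $K_M$ and set $k=n-\nu$. The metrics $g(t)/t$ have bounded curvature and, by \cite{GT}, bounded diameter. They therefore carry approximate nilpotent symmetries \cite{CFG}. The linear evolution of the K\"ahler class shows that, on most of $M$, lengths cannot shrink much along the flow. From this we deduce that the orbits of the symmetry all have real dimension $2k$, that they are asymptotically complex, and that $-t\Ric$ approaches the projection onto their normal spaces. The flow thus stretches the normal directions and leaves the orbit directions almost unchanged. This takes the place of the implicit function theorem: the vectors whose lengths grow slowly form a holomorphic subbundle of $TM$. The orbits have bounded volume in a fixed metric for cohomological reasons, so they converge to compact leaves of this subbundle. These leaves are the fibres of the Iitaka fibration.

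The use of collapsing theory for Type III flows, and the evolution of the orbit volume in Lemma \ref{sub}, go back to Lott \cite{Lott}. Our upper bound on the dimension of the orbits is a form of Bott's vanishing argument, and the slow subbundle is found by the invariant cone method of hyperbolic dynamics.

\subsubsection{The curvature on a single fibre}

For semiample $K_M$, Fong and Zhang \cite{FZ20} showed that the singularity type near a given fibre $M_y=f^{-1}(y)$ is independent of $\omega_0$. They suggested that it should be determined by the fibre itself and asked for estimates on the blow-up rate. Our second result identifies the Type III fibres and gives a lower bound on all others.

We say that $TM$ is \emph{numerically flat along $M_y$} if $u^*TM$ and its dual are nef for every holomorphic map $u$ from a compact connected K\"ahler manifold to $M_y$.

\begin{mtheorem}[Curvature gap]\label{thmB}
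Let $g(t)$ be a K\"ahler-Ricci flow on a compact K\"ahler manifold $M$ with $K_M$ semiample and with Iitaka fibration $f:M\to Y$. For $y\in Y$, the following are equivalent.
\begin{enumerate}
\item $f$ is Seifert at $y$.
\item $|\Rm(g(t))|_{g(t)}\leq Ct^{-1}$ on a neighbourhood of $M_y$.
\item $\inf_{t\geq0}\max_{M_y}|\Rm(g(t))|_{g(t)}=0$.
\item $TM$ is numerically flat along $M_y$.
\end{enumerate}
In particular, either the flow is of Type III or $\max_M|\Rm(g(t))|_{g(t)}\geq c>0$ for all $t$.
\end{mtheorem}

A static Ricci-flat K3 surface shows that this lower bound is sharp. The implication (i)$\implies$(ii) follows the method of \cite{GTZ,FZ15,HT,TZ,FZ20}, and the main point is the converse. Unlike Theorem \ref{thmA}, this result assumes semiampleness.

\subsection{Outline of paper}

Section \ref{prelim} collects what we need on the flow, on Killing fields, on collapsing, and on compact foliations. Theorem \ref{thmA} is proved in Section \ref{proofA}. There, Proposition \ref{asymptotic} describes the asymptotic geometry of a Type III flow and Proposition \ref{foliation} turns this into a holomorphic foliation. Section \ref{proofB}, which is independent of Section \ref{proofA}, contains the proof of Theorem \ref{thmB}.

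\section{Preliminaries}\label{prelim}

\subsection{The K\"ahler-Ricci flow}

Let $g(t)$ be an immortal solution of \eqref{flow}, let $J$ be the complex structure, and write $|\cdot|_t$ for the norm of $g(t)$. We view $\Ric$ as a Hermitian endomorphism. The sum of its $n$ eigenvalues is denoted by $R$ and the sum of their squares by $|\Ric|^2$. Let $\Delta=\tr_\omega\ddb$ be half the Riemannian Laplacian. Then
$$\partial_tg=-\Ric,\qquad(\partial_t-\Delta)R=|\Ric|^2.$$

The class $\kappa=-2\pi c_1(M)$ is nef and $[\omega(t)]=[\omega_0]+t\kappa$. Hence $\mathcal{V}(t)=\int_M\omega(t)^n$ is a polynomial with non-negative coefficients. Its degree $\nu$ is the numerical dimension of $K_M$, and $\kappa^\nu\neq0$. We set
$$k=n-\nu,\qquad\mu_t=\frac{\omega(t)^n}{\mathcal{V}(t)},\qquad\hat g_t=\frac{g(t)}{t}.$$
For $t\geq1$, the volume of $\hat g_t$ is comparable to $t^{-k}$.

We use the following two results, restated for the unnormalised flow.

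\begin{theorem}[{\cite[Theorem C]{GT}}]\label{diam}
For every immortal flow, the diameter of $(M,\,\hat g_t)$ is bounded for $t\geq1$.
\end{theorem}

\begin{theorem}[{\cite[Section 2]{ST}}]\label{songtian}
Suppose that $K_M$ is semiample, with Iitaka fibration $f:M\to Y\subset\mathbb{P}^N$, so that $\dim Y=\nu$. Let $\chi\in\kappa$ be the pullback of a multiple of the Fubini-Study form. Then for $t\geq1$, we can write $\omega(t)=\omega_0+t\chi+t\,\ddb\varphi$, and
$$|\varphi|+|t\partial_t\varphi|\leq C,\qquad C^{-1}t^\nu\omega_0^n\leq\omega(t)^n\leq Ct^\nu\omega_0^n,\qquad t\chi\leq C\omega(t).$$
\end{theorem}

Theorem \ref{songtian} is needed only in Section \ref{proofB}.

\subsection{Killing fields}

For a Killing field $V$, put $\|V\|^2=|V|^2+|\nabla V|^2$. At each point of a connected manifold, this is a Euclidean norm on the space of Killing fields.

\begin{lemma}\label{killing}
Let $\mathfrak{a}$ be a nilpotent Lie algebra of Killing fields on a connected Riemannian manifold. Then every element of $\mathfrak{a}$ with a zero is central, and evaluation is injective on $\mathfrak{a}$ at every point where it has maximal rank.
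\end{lemma}

\begin{proof}
Suppose that $W(x)=0$. Then $\operatorname{ad}W$ is skew for the norm $\|\cdot\|$ at $x$. Being nilpotent, it vanishes. If the rank is maximal at $x$, then near $x$ we have $W=\sum f_aV_a$, where $V_a\in\mathfrak{a}$ are pointwise independent and $f_a(x)=0$. The image of $\nabla W(x)$ lies in the span of the $V_a(x)$, and $\nabla_{V_a}W=\nabla_WV_a=0$ at $x$. Thus $\nabla W(x)$ is skew with square zero. It therefore vanishes, and $W=0$.
\end{proof}

\begin{lemma}\label{sub}
Let $V_1,\ldots,V_l$ be commuting vector fields that are Killing for every metric of a solution of $\partial_sg=-\Ric$. Then $w=|V_1\wedge\ldots\wedge V_l|^2$ satisfies $(\partial_s-\Delta)w\leq0$.
\end{lemma}

\begin{proof}
At a zero of $w$, we have $\partial_sw=0$ and $\Delta w\geq0$. Elsewhere, let $G_{ab}=g(V_a,\,V_b)$. Bochner's formula gives $(\partial_s-\Delta)G_{ab}=-\langle\nabla V_a,\,\nabla V_b\rangle$. After a constant change of basis, $G$ is the identity at the point in question, and there
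$$(\partial_s-\Delta)\log\det G=-\sum_b|\nabla V_b|^2+\frac12\sum_{a,\,b}|\nabla G_{ab}|^2.$$
Since the fields commute, $\nabla G_{ab}=-2\nabla_{V_a}V_b$, and this vector is orthogonal to every $V_c$. As $\nabla V_b$ is skew, it follows that $|\nabla V_b|^2\geq2\sum_a|\nabla_{V_a}V_b|^2$. Hence $\log w$ is a subsolution, and so is $w$.
\end{proof}

\begin{lemma}\label{ricciflat}
Let $\mathfrak{a}$ be a nilpotent Lie algebra of holomorphic Killing fields acting locally freely on a K\"ahler manifold, with complex orbits. Then every $V\in\mathfrak{a}$ is parallel for the induced metric on each orbit, and $\Ric(V)=0$.
\end{lemma}

\begin{proof}
Each orbit is locally a nilpotent Lie group with a left-invariant K\"ahler structure. Such a group is abelian \cite{Hano}. Indeed, its Ricci form is the differential of an invariant form, so its scalar curvature vanishes by unimodularity, whereas a non-abelian nilpotent group has negative scalar curvature. The first assertion follows.

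In particular, the orbit directions contribute nothing to $\operatorname{div}(JV)$. Write $JV=\sum f_aV_a$ with $V_a\in\mathfrak{a}$. For $h$ normal to the orbit, $\langle\nabla_hJV,\,h\rangle=\sum f_a\langle\nabla_hV_a,\,h\rangle=0$. Thus $\operatorname{div}(JV)=0$. For a holomorphic Killing field, $\rho(V,\,\cdot)$ is a constant multiple of $d\operatorname{div}(JV)$, which gives the second assertion.
\end{proof}

\subsection{Collapsing with bounded curvature}\label{collapse}

In this subsection, the flow is of Type III. By Shi's estimates and Theorem \ref{diam}, the metrics $\hat g_t$, $t\geq1$, have uniformly bounded diameter, curvature, and derivatives of curvature. Constants attached to a sequence may depend on the sequence, but not on its index.

\begin{definition}
Let $t_i\to\infty$. A \emph{symmetry of rank $m$ along $(t_i)$} is a sequence of Riemannian metrics $\gamma_i$ on $M$ and of locally constant sheaves $\n_i$ of $m$-dimensional nilpotent Lie algebras of $\gamma_i$-Killing fields, with the following properties.
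\begin{enumerate}
\item $\gamma_i-\hat g_{t_i}\to0$ in $C^j(\hat g_{t_i})$ for every $j$.
\item The oriented orthonormal frame bundle $P_i$ of $\gamma_i$ is a fibre bundle $P_i\to Z_i$ with compact nilmanifold fibres $\Lambda_i\backslash N_i$ and affine structure group. The lift of $\n_i$ to $P_i$ is the sheaf of right-invariant vector fields along the fibres.
\item The intrinsic diameters of these fibres tend to zero.
\end{enumerate}
Give $Z_i$ the quotient metric and set $v_i=\vol(Z_i)$. The symmetry is \emph{full} if $\inf_iv_i>0$.
\end{definition}

The structure theorem for collapse with bounded curvature and diameter now reads as follows.

\begin{theorem}[{\cite{Fuk}, \cite[Sections 2--4 and Appendix 1]{CFG}}]\label{cfg}
Every sequence $t_i\to\infty$ has a subsequence along which there is a full symmetry.
\end{theorem}

In these references, the frame bundles of $\hat g_{t_i}$ fibre equivariantly over their Gromov-Hausdorff limit, which is a smooth manifold, and the invariant metric is obtained by averaging. Averaging the solder form identifies the fibred bundle with $P_i$. Rank zero corresponds to the absence of collapse.

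Fix a symmetry. We compute $\|V\|$ with respect to $\gamma_i$, so that it is the length of the lift of $V$ to $P_i$, and we extend this norm to exterior powers of $\n_i$. It dominates the $\gamma_i$-length of the corresponding multivector on $M$. The equation $\nabla^2V=\Rm*V$ shows that
\begin{equation}\label{harnack}
\big|d\log\|\tau\|\big|\leq C
\end{equation}
for every non-zero local section $\tau$ of an exterior power of $\n_i$.

The monodromy of $\n_i$ preserves the lattice spanned by $\log\Lambda_i$, and this lattice meets the centre in a lattice. The top exterior powers of $\n_i$ and of its centre therefore have non-zero sections $\sigma_i$ and $\zeta_i$, defined on all of $M$ up to sign. We normalise $\sigma_i$ so that $\Lambda_i$ has covolume one. Then $\|\sigma_i\|$ is the volume of the corresponding fibre of $P_i\to Z_i$. By \eqref{harnack}, the maximum and minimum of $\|\sigma_i\|$ on $M$ are uniformly comparable, and likewise for $\|\zeta_i\|$.

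\begin{lemma}\label{volumes}
For every symmetry, $v_i\leq C$ and $C^{-1}t_i^{-k}\leq v_i\|\sigma_i\|\leq Ct_i^{-k}$. Moreover, if all full symmetries have the same rank $m$, then every symmetry of rank $m$ is full.
\end{lemma}

\begin{proof}
The manifolds $Z_i$ have bounded diameter and, by O'Neill's formula, sectional curvature bounded below. Hence $v_i\leq C$. The second estimate is the coarea formula for $P_i\to Z_i$.

Suppose that $v_i\to0$ along a subsequence for a symmetry of rank $m$. By the continuity of volume under a lower curvature bound \cite[Section 10]{BGP}, every limit of the $Z_i$ has dimension less than $\dim P_i-m$. These are also the limits of the frame bundles of $\hat g_{t_i}$. But along a further subsequence there is a full symmetry, by assumption of rank $m$, and the same theorem then gives a limit of dimension exactly $\dim P_i-m$.
\end{proof}

A symmetry at one time is also a symmetry at comparable times.

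\begin{lemma}\label{transport}
Let $(\gamma_i,\,\n_i)$ be a symmetry along $(t_i)$.
\begin{enumerate}
\item If $T_i$ are tensor fields bounded in every $C^j(\hat g_{t_i})$, then there are $\n_i$-invariant tensor fields $\overline{T}_i$ with $T_i-\overline{T}_i\to0$ in every $C^j(\hat g_{t_i})$.
\item There exist $S_i\to\infty$ such that, whenever $S_i^{-1}\leq s_i\leq S_i$, the same sheaves $\n_i$ belong to a symmetry along $(s_it_i)$, with the same sections $\sigma_i$ and $\zeta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $T_i$ as an equivariant vector-valued function on $P_i$ and let $\overline{T}_i$ be its average over each fibre of $P_i\to Z_i$. The structure group of the frame bundle and the standard horizontal vector fields commute with the lift of $\n_i$. They therefore permute these fibres and preserve their Haar probability measures. Thus $\overline{T}_i$ is an invariant tensor field, and averaging commutes with covariant differentiation. The oscillation of $\nabla^jT_i$ on a fibre is at most a constant times the diameter of the fibre. This proves (i).

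For $s$ in a compact subset of $(0,\,\infty)$, the metrics $\hat g_{st_i}$ are uniformly equivalent to $\hat g_{t_i}$ and bounded in every $C^j(\hat g_{t_i})$. Apply (i) to them. The Gram-Schmidt process identifies the frame bundles of the averaged metrics with $P_i$, equivariantly for $\n_i$ and with bounded distortion. A diagonal argument now gives (ii).
\end{proof}

We call the symmetry in (ii) the \emph{transport} to $(s_it_i)$.

Fix a small radius $r>0$ such that the exponential maps of $\hat g_t$ have distortion at most $2$ on the Euclidean ball $\BB$ of radius $r$. Given a symmetry and points $x_i\in M$, pull everything back to $\BB$ by the exponential map of $\hat g_{t_i}$ at $x_i$. Along a subsequence, $J$ and the flows $t_i^{-1}g(st_i)$ converge smoothly to a K\"ahler-Ricci flow $g_\infty(s)$, $s>0$, on $\BB$. A basis of $\n_i$ that is orthonormal for $\|\cdot\|$ at $x_i$ subconverges to a basis of an $m$-dimensional nilpotent Lie algebra $\n_\infty$. We call these data a \emph{local limit}. By Lemma \ref{transport}(i), $\n_\infty$ preserves $J$ and every $g_\infty(s)$. In particular, its elements are real analytic in holomorphic coordinates.

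\begin{lemma}\label{spread}
Let $F_i\geq0$ be continuous functions on $M$ that subconverge locally uniformly in every local limit. Suppose that $\mu_{t_i}\{F_i\leq\varepsilon_i\}\geq c>0$ for some $\varepsilon_i\to0$.
\begin{enumerate}
\item In some local limit, the limit function vanishes on a set of positive measure.
\item If every limit function that vanishes on a set of positive measure vanishes identically, then $\max_MF_i\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic flow preserves the Liouville measure. So for $A\subset M$, the $\mu_{t_i}$-average over $x$ of the Euclidean measure of $\BB\cap\exp_x^{-1}(A)$ is $\mu_{t_i}(A)\vol(\BB)$. Take $A=\{F_i\leq\varepsilon_i\}$ and choose $x_i$ where at least this average is attained. This gives (i).

Under the hypothesis of (ii), it follows that $F_i\to0$ on the ball of radius $r/2$ about $x_i$ along a subsequence. In a local limit centred at any points of these balls, the limit function vanishes on an open set, hence identically. The radius can therefore be increased by $r/2$. By the diameter bound, finitely many such steps cover $M$. As this applies to every subsequence, (ii) follows.
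\end{proof}

\subsection{Compact foliations}

\begin{lemma}\label{reeb}
Let $\mathcal{F}$ be a non-singular holomorphic foliation on an open subset of $M$ whose leaves are compact and of uniformly bounded volume. Then the leaf space is a normal complex space. If the real Chern classes of $TM$ vanish on a leaf $L$, then the projection to the leaf space is Seifert at $L$.
\end{lemma}

\begin{proof}
A foliation with compact leaves of bounded volume has finite holonomy groups and a Hausdorff leaf space \cite{Eps}. Linearise the holonomy group of $L$ on a transversal ball $B$. By Reeb stability, $L$ has a saturated tubular neighbourhood whose holonomy cover admits an equivariant proper holomorphic submersion onto $B$. The quotients of such balls are charts for the leaf space.

The central fibre of this submersion has trivial normal bundle, so its real Chern classes vanish. A compact K\"ahler manifold with $c_1=c_2=0$ is flat for a suitable K\"ahler metric \cite{Yau}, hence is finitely covered by a torus. Choose a normal subgroup of finite index in $\pi_1(L)$ contained in the fundamental group of this torus, and let $M'$ be the corresponding cover of the tubular neighbourhood. Small deformations of a complex torus are complex tori, so Definition \ref{seifert} is satisfied after shrinking $B$.
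\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{proofA}

Throughout this section, $g(t)$ is a Type III flow on $M$. We start by comparing the metrics at two different times.

\begin{lemma}\label{compare}
There exists $C_0$ such that for all $1\leq t\leq t'$,
$$\int_M\tr_{\omega(t')}\omega(t)\,d\mu_{t'}\leq n,\qquad\int_M\tr_{\omega(t)}\omega(t')\,d\mu_t\leq n\,\frac{t'}{t},\qquad\mu_{t'}\leq C_0\,\mu_t.$$
\end{lemma}

\begin{proof}
The first two inequalities hold because $[\omega(t')]-[\omega(t)]$ and $\frac{t'}{t}[\omega(t)]-[\omega(t')]$ are nef. For the third, let $h_\tau=\log(d\mu_\tau/d\mu_t)$. Then $h_t=0$, $|\partial_\tau h_\tau|\leq C/\tau$, and $\ddb h_\tau=\rho(t)-\rho(\tau)$. The function $\psi=\frac{1}{t'}\int_t^{t'}h_\tau\,d\tau$ therefore satisfies
$$|h_{t'}-\psi|\leq C\,\frac{t}{t'}\log\frac{t'}{t}+\frac{C}{t'}\int_t^{t'}\log\frac{t'}{\tau}\,d\tau\leq C$$
and
$$\ddb\psi=\frac{(t'-t)\rho(t)+\omega(t')-\omega(t)}{t'}\geq-C\,\frac{\omega(t)}{t}.$$
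Thus $\Delta_{\hat g_t}e^\psi\geq-Ce^\psi$ and $\int_Me^\psi\,d\mu_t\leq C$. The Ricci curvature and diameter bounds for $\hat g_t$ give a uniform Sobolev inequality with respect to the probability measure $\mu_t$. Moser iteration then yields $\psi\leq C$, whence $h_{t'}\leq C$.
\end{proof}

As a consequence, the orbits of a symmetry cannot shrink everywhere under the flow.

\begin{lemma}\label{noshrink}
Fix a symmetry along $(t_i)$. Let $\tau_i$ be either $\sigma_i$ or $\zeta_i$, and let $l$ be its degree.
\begin{enumerate}
\item For every $\delta>0$, there exists $\eta>0$ such that $\mu_{t_i}\{|\tau_i|_{\hat g_{t_i}}<\eta\|\tau_i\|\}\leq\delta$ for large $i$.
\item There exists $c>0$ such that $\max_M|\tau_i|_t\geq c\,t_i^{l/2}\max_M\|\tau_i\|$ for large $i$ and all $t\geq t_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, then by Lemma \ref{spread}(i), the limit of $\tau_i/\|\tau_i\|(x_i)$ in some local limit vanishes on a set of positive measure. Being real analytic, it vanishes identically. But it is the wedge product of a basis of a nilpotent algebra of Killing fields, which contradicts Lemma \ref{killing}.

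Now take $\delta=1/(4C_0)$. By Lemma \ref{compare}, the set in (i) has $\mu_t$-measure at most $\frac14$, and $g(t_i)\leq2n\,g(t)$ outside a set of $\mu_t$-measure at most $\frac12$. At a point lying in neither set, $|\tau_i|_t\geq(2n)^{-l/2}t_i^{l/2}\eta\|\tau_i\|$. Together with \eqref{harnack}, this gives (ii).
\end{proof}

For a non-zero tangent vector $v$, define its growth rate by
$$q_v(t)=t\,\partial_t\log|v|_t^2=-\frac{t\Ric(v,\,v)}{|v|_t^2}.$$

\begin{prop}[Asymptotic structure]\label{asymptotic}
The following hold.
\begin{enumerate}
\item As $t\to\infty$, $k$ eigenvalues of $-t\Ric(g(t))$ tend to $0$ and $\nu$ eigenvalues tend to $1$, uniformly on $M$. Moreover, uniformly in $v$,
\begin{equation}\label{logistic}
t\,q_v'=q_v(1-q_v)+o(1).
\end{equation}
\item There is a sequence $t_i\to\infty$ such that through every point of $M$ there passes an immersed closed connected oriented manifold $\Sigma_i$ of real dimension $2k$ with
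$$\kappa|_{\Sigma_i}=0,\qquad\vol_{g(t_i)}(\Sigma_i)\leq C,\qquad\sup_{0\neq v\in T\Sigma_i}|q_v(t_i)|\to0.$$
The constant $C$ does not depend on the point.
\end{enumerate}
\end{prop}

\begin{proof}
We first rule out singular orbits.

\begin{claim}\label{free}
For every symmetry and all large $i$, no non-zero germ of $\n_i$ has a zero.
\end{claim}

\begin{proof}
Suppose that this fails along a subsequence. By Lemma \ref{killing}, the multivector $\zeta_i$ then vanishes somewhere on $M$. Set
$$w_i(x,\,s)=|\zeta_i(x)|^2_{st_i},\qquad W_i(s)=\max_Mw_i(\cdot\,,\,s),$$
and scale $\zeta_i$ so that $W_i(1)=1$. The Type III bound makes $\log W_i$ uniformly Lipschitz in $\log s$, so we may assume that $W_i\to W$ locally uniformly on $(0,\,\infty)$.

Lemma \ref{noshrink}(ii) with $t=t_i$ shows that $t_i^{l/2}\|\zeta_i\|$ is bounded. Hence $w_i$ subconverges smoothly in every local limit, and Lemma \ref{sub} applies to the limit function. It follows that $(\partial_s-\Delta)w_i\leq o(1)$ along the flows $t_i^{-1}g(st_i)$, uniformly on $M$ and locally uniformly in $s$. By the maximum principle, $W$ is non-increasing. By Lemma \ref{noshrink}(ii) again, $W(s)\geq c>0$ for $s\geq1$. So $W$ has a positive limit as $s\to\infty$. After transporting the symmetry by a sequence $s_i\to\infty$ that grows slowly enough, and rescaling $\zeta_i$, we may assume that $W\equiv1$.

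In every local limit, $w_\infty$ is now a subsolution bounded above by $1$. By the strong maximum principle, if $w_\infty(\cdot\,,\,1)$ equals $1$ at one point of $\BB$, then it equals $1$ everywhere. In particular, $F_i=1-w_i(\cdot\,,\,1)$ tends to zero on the ball of radius $r/2$ about a maximum point of $w_i(\cdot\,,\,1)$. This ball has $\mu_{t_i}$-measure bounded below by volume comparison. Lemma \ref{spread}(ii) then gives $w_i(\cdot\,,\,1)\to1$ uniformly on $M$, although $\zeta_i$ has a zero.
\end{proof}

Next we compute the rank.

\begin{claim}\label{rank}
Every full symmetry has rank $2k$, and all of its transports are full. For large $i$, the class $\kappa$ vanishes on the orbits of $\n_i$.
\end{claim}

\begin{proof}
Fix $i$ large. Average $J$ as in Lemma \ref{transport}(i), take the $\gamma_i$-skew part, and then take the orthogonal factor in its polar decomposition. The result is an $\n_i$-invariant almost complex structure close to $J$. Its canonical bundle is isomorphic to $K_M$ as a smooth line bundle and has an invariant unitary connection $\nabla$.

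For $V\in\n_i$, the operator $\mathcal{L}_V-\nabla_V$ on this bundle is multiplication by an imaginary function, depending linearly on $V$. By Claim \ref{free}, this function equals $a(V)$ for a unique imaginary one-form $a$ that vanishes on the normal spaces of the orbits. The connection $\nabla+a$ is invariant and agrees with $\mathcal{L}_V$ in the direction $V$. Its curvature is therefore annihilated by every $V\in\n_i$. Thus $\kappa$ is represented by a two-form whose kernel contains the orbit directions. It follows that $\kappa$ vanishes on the orbits. Since $\kappa^\nu\neq0$, it also follows that $2\nu\leq2n-m$, that is, $m\leq2k$.

For the reverse inequality, transport the symmetry to $(\delta_it_i)$, where $\delta_i\to0$ slowly. Lemmas \ref{noshrink}(ii) and \ref{volumes}, applied to the transport, give the first inequality in
$$c\,(\delta_it_i)^{\frac m2-k}\leq\max_M|\sigma_i|_{t_i}\leq C\,t_i^{\frac m2-k}.$$
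The second is Lemma \ref{volumes} for the original symmetry, which is full. Hence $m\geq2k$. The assertion about transports is now the last part of Lemma \ref{volumes}.
\end{proof}

\begin{claim}\label{complex}
In every local limit of a full symmetry, the orbits of $\n_\infty$ are complex on the dense open set where $\n_\infty$ acts locally freely.
\end{claim}

\begin{proof}
This set is open and dense by Lemma \ref{killing} and analyticity. If $\nu=0$, then the orbits are open and there is nothing to prove, so assume that $\nu\geq1$.

Transport the symmetry to $t_i'=s_it_i$, where $s_i\to\infty$ slowly. The transport is full of rank $2k$, so $|\sigma_i|_{t_i'}\leq C$ on $M$. Let $G_i$ be the set on which
$$g(t_i)\leq L\,g(t_i'),\qquad g(t_i')\leq Ls_i\,g(t_i),\qquad\frac{d\mu_{t_i'}}{d\mu_{t_i}}\geq\frac1L,\qquad|\sigma_i|_{t_i}\geq\frac1L.$$
By Lemma \ref{compare}, the first three conditions fail on sets of $\mu_{t_i'}$-measure at most $n/L$, $C_0n/L$, and $1/L$, respectively. By Lemmas \ref{volumes}, \ref{compare}, and \ref{noshrink}(i), the fourth fails on a set of arbitrarily small $\mu_{t_i'}$-measure when $L$ is large. Fix $L$ such that $\mu_{t_i'}(G_i)\geq\frac12$ for large $i$. Then $\mu_{t_i}(G_i)\geq1/(2C_0)$.

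At a point of $G_i$, we compare $g(t_i')$ with $g(t_i)$ in two ways. On the tangent space of the orbit, the relative eigenvalues are at least $1/L$ and have bounded product. They are therefore bounded above. On the whole tangent space, the $n$ Hermitian eigenvalues are at most $Ls_i$, and their product is at least $L^{-1}\mathcal{V}(t_i')/\mathcal{V}(t_i)\geq cs_i^\nu$. The product of any $k+1$ of them is therefore at least $cs_i$.

Let $V_0,\ldots,V_k$ be germs of $\n_i$ with $\|V_a\|\leq1$ at this point, and set $\Xi=V_0^{1,0}\wedge\ldots\wedge V_k^{1,0}$. The two comparisons give
$$cs_i\,|\Xi|^2_{\hat g_{t_i}}\leq|\Xi|^2_{t_i^{-1}g(t_i')}\leq C.$$
Define $F_i(x)$ to be the maximum of $|\Xi|^2_{\hat g_{t_i}}$ over all such germs at $x$. Then $F_i\leq C/s_i$ on $G_i$. In a local limit, the multivectors $\Xi$ are holomorphic, so Lemma \ref{spread}(ii) shows that $F_i\to0$ uniformly. In every local limit, the values of $\n_\infty$ at a point thus lie in a complex subspace of dimension at most $k$. Where the action is locally free, they fill this subspace.
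\end{proof}

We can now identify the limit flows.

\begin{claim}\label{model}
In every local limit of a full symmetry, $\n_\infty$ acts locally freely on all of $\BB$. The tangent spaces of its orbits form a complex subbundle $D$, and $-s\Ric(g_\infty(s))$ is the orthogonal projection onto $D^\perp$. For every vector $v$, we have $|v|^2_{g_\infty(s)}=a+bs$ for constants $a,\,b\geq0$.
\end{claim}

\begin{proof}
By Claim \ref{complex} and Lemma \ref{ricciflat}, $\Ric(g_\infty(s))$ annihilates $\n_\infty$ and has complex rank at most $\nu$. By Theorem \ref{cfg}, it follows that all but $\nu$ of the eigenvalues of $t\Ric(g(t))$ tend to zero uniformly as $t\to\infty$.

Suppose that $\nu\geq1$. Then $t^2|\Ric|^2\geq(tR)^2/\nu-o(1)$. The bounded function $u(t)=\min_MtR$ therefore satisfies
$$t\,u'\geq u+\frac{u^2}{\nu}-o(1)$$
for almost every $t$, which forces $\liminf_{t\to\infty}u\geq-\nu$. On the other hand,
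$$\int_MtR\,d\mu_t=-\frac{t\mathcal{V}'(t)}{\mathcal{V}(t)}\to-\nu.$$
The functions $tR$ are uniformly Lipschitz for $\hat g_t$, and balls of a fixed radius have $\mu_t$-measure bounded below. Hence $tR\to-\nu$ uniformly. In every local limit, $R=-\nu/s$, and so $|\Ric|^2=\partial_sR=\nu/s^2$. Equality in the Cauchy-Schwarz inequality shows that $-s\Ric$ is an orthogonal projection of complex rank $\nu$. This conclusion is immediate if $\nu=0$.

Let $D$ be its kernel. On a dense set, $D$ is spanned by $\n_\infty$, so it does not depend on $s$. The flow equation shows that $g_\infty(s)(e,\,\cdot)$ is constant in $s$ for $e\in D$. Hence $D^\perp$ does not depend on $s$ either, and $g_\infty(s)=s\,g_\infty(1)$ on $D^\perp$. This gives the formula for $|v|^2$.

Finally, suppose that $V\in\n_\infty$ vanishes at $x$. As $V$ is a section of $D$, the image of $\nabla V(x)$ lies in $D$. By Lemma \ref{ricciflat} and continuity, $\langle\nabla_eV,\,e'\rangle=0$ for $e,\,e'\in D$. The skew map $\nabla V(x)$ thus has square zero, and so $V=0$.
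\end{proof}

The function $q=bs/(a+bs)$ solves $sq'=q(1-q)$. Part (i) therefore follows from Claim \ref{model} and Theorem \ref{cfg}, by taking a local limit along any sequence that would violate it.

For part (ii), choose a full symmetry and let $\Sigma_i$ be the fibre of $P_i\to Z_i$ through a frame at the given point. By Claim \ref{free}, its projection to $M$ is an immersion. The induced $\gamma_i$-volume is at most $\|\sigma_i\|\leq Ct_i^{-k}$, so the induced $g(t_i)$-volume is bounded. The class $\kappa$ vanishes on $\Sigma_i$ by Claim \ref{rank}. In every local limit, the tangent spaces of the orbits converge to $D$ by Claim \ref{model}, which gives the statement about $q_v$.
\end{proof}

We next pass from the almost complex submanifolds $\Sigma_i$ to complex submanifolds of $M$. Set
$$E=\{v\in TM\;|\;|v|_t^2=O(t^{1/2})\textrm{ as }t\to\infty\}.$$
Each fibre $E_x$ is a complex linear subspace of $T_xM$.

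\begin{prop}[Holomorphic foliation]\label{foliation}
$E$ is an integrable holomorphic subbundle of $TM$ of rank $k$. Its leaves are compact and of uniformly bounded volume, and the real Chern classes of $TM$ vanish on each of them. Moreover, $q_v(t)\to0$ uniformly for $0\neq v\in E$.
\end{prop}

\begin{proof}
Fix $0<\varepsilon<\frac{1}{10}$. By Proposition \ref{asymptotic}(i), there exists $T=T(\varepsilon)$ such that for $t\geq T$, every eigenvalue of $-t\Ric$ lies within $\varepsilon$ of $0$ or of $1$, and
$$t\,q_v'\geq\frac{\varepsilon}{2}\qquad\textrm{whenever}\qquad\varepsilon\leq q_v\leq1-\varepsilon.$$
Each of the conditions $q_v>\varepsilon$ and $q_v\geq1-\varepsilon$ is thus preserved forwards in time, and the first eventually implies the second. Consequently,
\begin{equation}\label{charE}
E\setminus\{0\}=\{v\neq0\;|\;q_v(t)\leq\varepsilon\textrm{ for all }t\geq T(\varepsilon)\}.
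\end{equation}
As $\varepsilon$ is arbitrary, the last assertion of the proposition follows.

For $t\geq T$, let $E_t$ and $H_t$ be the sums of the eigenspaces of $-t\Ric$ with eigenvalues near $0$ and near $1$, respectively. These are smooth complex subbundles of ranks $k$ and $\nu$. Integrating the bounds on $q$, we obtain
\begin{equation}\label{growth}
\begin{aligned}
|u|_t^2&\leq(t/T)^{1+\varepsilon}|u|_T^2&&\textrm{for all }u,\\
|e|_t^2&\leq(t/T)^{\varepsilon}|e|_T^2&&\textrm{for }e\in E_t\cup E,\\
|w|_t^2&\geq(t/T)^{1-\varepsilon}|w|_T^2&&\textrm{for }w\in H_T.
\end{aligned}
\end{equation}

\begin{claim}\label{converge}
$E$ is a continuous subbundle of rank $k$. The bundles $E_t$, and the tangent spaces of the $\Sigma_i$, converge to $E$ uniformly with respect to $g(T)$.
\end{claim}

\begin{proof}
By \eqref{charE}, $E$ meets $H_T$ trivially, so $\dim_{\C}E_x\leq k$. Suppose that $v_j\to v\neq0$ in $TM$ and that $q_{v_j}(t_j)\leq\varepsilon$ for some $t_j\to\infty$. Then $q_{v_j}\leq\varepsilon$ on $[T,\,t_j]$, and so $v\in E$. Hence any limit of the real $2k$-planes in the statement, taken at points $x_j\to x$, is contained in $E_x$ and therefore equals $E_x$. The claim follows by compactness of the Grassmann bundle.
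\end{proof}

\begin{claim}
$E$ is holomorphic.
\end{claim}

\begin{proof}
Identify $TM$ with the holomorphic tangent bundle. For a local section $e$ of $E_t$ and a vector $u$, the class of $(\bar\partial e)(u)$ modulo $E_t$ is tensorial in $e$ and does not involve any metric. Since $q_v(T)\leq\varepsilon$ for $v\in E_t$, we have $TM=E_t\oplus H_T$. The class is therefore represented by a unique $w\in H_T$.

The bundle $E_t$ is a spectral subbundle of $t\Ric$ with a uniform spectral gap, and $|\nabla(t\Ric)|_t\leq Ct^{-1/2}$ by Shi's estimates. Hence the $g(t)$-distance from $w$ to $E_t$ is at most $Ct^{-1/2}|u|_t|e|_t$. If $w\neq0$, then $q_w(t)\geq1-\varepsilon$, so this distance is at least $\frac12|w|_t$. Now \eqref{growth} gives
$$|w|_T\leq C\,t^{\frac{3\varepsilon-1}{2}}\,|u|_T\,|e|_T.$$
In a suitable local holomorphic frame, $E_t$ and $E$ are the graphs of matrix-valued functions $A_t$ and $A$. We have shown that $A_t\to A$ and $\bar\partial A_t\to0$ uniformly. Thus $A$ is holomorphic.
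\end{proof}

We now use the fact that volume is cohomological. By Claim \ref{converge}, the tangent spaces of $\Sigma_i$ are almost complex for the fixed metric $g(T)$. So for large $i$, the form $\omega(T)^k$ has constant sign on $\Sigma_i$ and is comparable to the induced volume form. Since $\kappa|_{\Sigma_i}=0$, the forms $\omega(T)$ and $\omega(t_i)$ are cohomologous on $\Sigma_i$. Hence
$$\vol_{g(T)}(\Sigma_i)\leq C\left|\int_{\Sigma_i}\omega(T)^k\right|=C\left|\int_{\Sigma_i}\omega(t_i)^k\right|\leq C\vol_{g(t_i)}(\Sigma_i)\leq C.$$

By Claim \ref{converge} again, every point of $\Sigma_i$ is the centre of a piece of $\Sigma_i$ that is a graph of slope at most one over a coordinate ball of a fixed radius. Any sequence of such graphs subconverges in $C^1$ to an integral manifold of $E$. As $\Sigma_i$ can be chosen through any point $x$, the bundle $E$ is integrable.

The volume bound shows that a bounded number of these graphs cover $\Sigma_i$. Along a subsequence, the images of the $\Sigma_i$ thus converge to a compact set that contains $x$ and is covered by a bounded number of plaques. This set also contains a plaque of fixed size about each of its points, hence the whole leaf through $x$. That leaf is therefore compact, with volume bounded independently of $x$.

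Finally, for $e,\,e'\in E$, the Type III bound and \eqref{growth} show that the endomorphism $\Rm(e,\,e')$ has $g(t)$-norm at most $Ct^{\varepsilon-1}|e|_T|e'|_T$. The Chern forms of $g(t)$ therefore tend to zero on each leaf, and so the real Chern classes of $TM$ vanish there.
\end{proof}

\subsection*{Completion of the proof of Theorem \ref{thmA}}

By Proposition \ref{foliation} and Lemma \ref{reeb}, the projection $f:M\to Y$ onto the leaf space of $E$ is a Seifert torus fibration. It remains to show that a power of $K_M$ is the pullback of an ample line bundle.

Let $p:M'\to B$ be a chart as in Definition \ref{seifert}. The bundle $K_{M'}$ is trivial on each fibre, so it is the pullback of the line bundle $p_*K_{M'}$. These line bundles define an orbifold line bundle $L$ on $Y$, a power of which is an ordinary line bundle with $f^*L^\ell=K_M^\ell$.

Fix $t$ large and write $\omega=\omega(t)$. For a generator $\Omega$ of $p_*K_{M'}$, let $\phi(b)$ be the average of $\log(\omega^n/i^{n^2}\Omega\wedge\overline{\Omega})$ over $p^{-1}(b)$ with respect to $\omega^k$. Averages are unchanged by finite covers, so $|\Omega|^2=e^{-\phi}$ defines a smooth Hermitian metric on $L$. The fibres of $p$ all have the same volume, and integration along them commutes with $\partial$ and $\bar\partial$. Hence the curvature of this metric is
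$$\ddb\phi=\frac{p_*(-\rho\wedge\omega^k)}{\int_{p^{-1}(0)}\omega^k}.$$
Let $w\neq0$ be $g(t)$-orthogonal to $E$. On $E\oplus\C w$, the form $-\rho\wedge\omega^k$ equals $\omega^{k+1}/(k+1)$ multiplied by the trace of $-\Ric$ over this subspace. By Propositions \ref{asymptotic}(i) and \ref{foliation}, the $g(t)$-angle between $E$ and $E_t$ tends to zero, so this trace is $(1+o(1))/t$. Therefore $\ddb\phi>0$ when $t$ is large.

A positive orbifold line bundle on a compact complex orbifold is ample \cite{Bai}. So $Y$ is a normal projective variety, $K_M$ is semiample, and $f$, having connected fibres, is the Iitaka fibration.

The converse follows from the implication (i)$\implies$(ii) of Theorem \ref{thmB} and the compactness of $Y$.\qed

\section{Proof of Theorem \ref{thmB}}\label{proofB}

The implication (ii)$\implies$(iii) is trivial. We prove the other three in turn.

\subsection*{Proof of (i)$\implies$(ii)}

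We work on the cover $p:M'\to B$ and shrink $B$ whenever convenient. The universal cover of $M'$ is $B\times\C^k$, with coordinates $(b,\,z)$. Its deck transformations are the translations $z\mapsto z+\lambda(b)$ by a lattice depending holomorphically on $b$. By the $\partial\bar\partial$-lemma on the fibres, there is a smooth function $\varrho$ on $M'$ such that $\omega_F=\omega_0+\ddb\varrho$ is flat on every fibre. Set
$$\omega_B=\ddb|b|^2,\qquad\alpha_t=\omega_B+t^{-1}\omega_F.$$

\begin{claim}\label{reference}
As $t\to\infty$, the pullback of $\alpha_t$ under $(b,\,z)\mapsto(b,\,\sqrt{t}\,z)$ converges smoothly on $B\times\{|z|\leq\delta\}$ to a K\"ahler form, for some $\delta>0$.
\end{claim}

\begin{proof}
Write $\omega_F=\ddb\Psi$ on $B\times\C^k$. The fibre coefficients $h_{\alpha\bar\beta}$ of $\omega_F$ depend only on $b$, so $\Psi-\sum h_{\alpha\bar\beta}z^\alpha\bar z^\beta$ is pluriharmonic in $z$. So are its derivatives. Invariance under the lattice shows that a coefficient of $\omega_F$ with $j$ base indices is $O((1+|z|)^j)$. By Liouville's theorem, it is a polynomial in $(z,\,\bar z)$ of degree at most $j$, with coefficients smooth in $b$. The stretched forms therefore converge smoothly. Along $z=0$, the limit is $\omega_B+i\sum h_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta$, which is positive.
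\end{proof}

For large $t$, the part $\{|z|\leq\delta/2\}$ of this chart covers $M'$. So $\alpha_t$ is a K\"ahler form with uniformly bounded curvature, $\alpha_t\geq c\,\omega_B$, and $\alpha_t^n$ is comparable to $t^{-k}\omega_0^n$. In particular, $t\partial_t\alpha_t=\omega_B-\alpha_t\leq C\alpha_t$.

Let $\hat\omega=\omega(t)/t$. As $\chi$ has a bounded potential near $M_y$, Theorem \ref{songtian} shows that $\hat\omega=\alpha_t+\ddb\psi$ with $|\psi|+|t\partial_t\psi|\leq C$, and that $\hat\omega^n$ is comparable to $\alpha_t^n$. Put $\Box=t\partial_t-\Delta_{\hat\omega}$ and $S=\tr_{\hat\omega}\alpha_t$. The parabolic Schwarz lemma and the identity $\Delta_{\hat\omega}\psi=n-S$ give
$$\Box\log S\leq CS+C,\qquad\Box\psi\geq S-C.$$
Let $\xi$ be the pullback of a smooth cutoff function on $\mathbb{P}^N$ that equals $1$ near $y$ and has small support. Since $\chi\leq C\hat\omega$, we have $|\nabla\xi|^2_{\hat\omega}+|\Delta_{\hat\omega}\xi|\leq C$. For large $A$, it follows that
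$$\Box\big(\log(\xi^2S)-A\psi\big)\leq-S+C\xi^{-2}$$
where $\xi>0$. The maximum principle yields $\xi^2S\leq C$. Together with the comparison of volume forms, this shows that $\hat\omega$ and $\alpha_t$ are uniformly equivalent near $p^{-1}(0)$.

In the chart of Claim \ref{reference}, the flows $t^{-1}g(st)$, $s\in[\frac12,\,1]$, are thus uniformly equivalent to the Euclidean metric. A K\"ahler-Ricci flow with this property has uniformly bounded curvature in the interior at the final time \cite{SW}. This is (ii).

\subsection*{Proof of (iii)$\implies$(iv)}

Let $u:W\to M_y$ be a holomorphic map from a compact connected K\"ahler manifold. Since $u^*\kappa=0$, the class $u^*[\omega(t)]=u^*[\omega_0]$ is independent of $t$. Given $\varepsilon>0$, choose $t$ with $|\Rm|_t\leq\varepsilon$ on $M_y$. The metric $g(t)$ induces metrics on the bundles $\mathcal{O}(1)$ over the projectivisations of $u^*TM$ and of its dual, with curvature at least $-C_n\varepsilon\,u^*\omega(t)$. So $c_1(\mathcal{O}(1))+C_n\varepsilon\,u^*[\omega_0]$ is nef in both cases. Now let $\varepsilon\to0$.

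\subsection*{Proof of (iv)$\implies$(i)}

We use the following facts from \cite[Section 1]{DPS} about holomorphic bundles on a compact connected K\"ahler manifold. Symmetric powers, exterior powers, and quotients of a nef bundle are nef. A non-zero section of the dual of a nef bundle has no zeros. If a bundle and its dual are both nef, then its real Chern classes vanish.

Let $F$ be the fibre $M_y$ with its reduced structure.

\begin{claim}\label{smoothfibre}
$F$ is a connected complex manifold of dimension $k$.
\end{claim}

\begin{proof}
We regard germs $h\in\mathcal{O}_{Y,\,y}$ as functions near $F$. For $h\neq0$, the order $\ord_xh$ is independent of $x\in F$. Indeed, let $j$ be its minimum on an irreducible component of $F$, and let $u$ be a K\"ahler resolution of this component. The Taylor term of $h$ of degree $j$ is a non-zero holomorphic section of $u^*\operatorname{Sym}^jT^*M$. By (iv), it has no zeros. So the order is constant on each component, and $F$ is connected.

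Fix $x\in F$. Consider germs $h_1,\ldots,h_\nu$ vanishing at $y$ such that $\theta=dh_1\wedge\ldots\wedge dh_\nu\not\equiv0$, and put $d_a=\ord_xh_a$. Choose them to minimise the non-negative integer
$$\ord_x\theta-\sum_a(d_a-1).$$
We assert that their leading forms $\Phi_1,\ldots,\Phi_\nu$ at $x$ are algebraically independent. If not, let $Q$ be a non-zero relation that is homogeneous for the weights $d_a$ and has least degree $d$. By minimality, $(\partial_aQ)(\Phi)\neq0$ for some $a$. Replace $h_a$ by $Q(h)$. This multiplies $\theta$ by a function of order $d-d_a$, but raises $d_a$ by more than $d-d_a$, contrary to our choice.

Since $h_a$ has order $d_a$ along $F$, its partial derivatives of order $d_a-1$ vanish on $F$ near $x$. Their differentials at $x$ are the corresponding derivatives of $\Phi_a$. Every $\Phi_a$ is invariant under translation by the common kernel of all these linear forms. By algebraic independence, this kernel has codimension at least $\nu$. Hence, near $x$, the set $F$ lies in a submanifold of dimension $k$. As every component of a fibre of $f$ has dimension at least $k$, it coincides with this submanifold.
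\end{proof}

If $k=0$, then $F$ is a point and $f$ is an isomorphism near it by Zariski's main theorem. So assume that $k\geq1$.

\begin{claim}\label{extend}
The tangent spaces of the smooth fibres of $f$ extend to a holomorphic subbundle of $TM$ near $F$.
\end{claim}

\begin{proof}
Let $\pi:\Gr_k(TM)\to M$ be the Grassmann bundle, a compact K\"ahler manifold, and let $\mathcal{S}$ be its tautological bundle. Each smooth fibre of $f$ lifts to $\Gr_k(TM)$ through its tangent spaces. The closure $\mathcal{G}$ of the union of these lifts is an analytic set mapped bimeromorphically onto $M$. We show that its only point over $x\in F$ is $T_xF$. Then $\mathcal{G}\to M$ is finite near $F$, hence an isomorphism there, and the claim follows.

A point of $\mathcal{G}$ over $x$ is a limit of points on the lifts $\widehat{F}_j$ of smooth fibres over $y_j\to y$. These lifts are homologous and so have the same volume. By Bishop's compactness theorem \cite{Bis}, they subconverge to an effective $k$-cycle that lies over $F$ and whose support contains the given point. Let $Z$ be an irreducible component of this cycle.

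Set $\lambda=c_1(\mathcal{S}^*)$. On $\widehat{F}_j$, this is the canonical class of a smooth fibre, which vanishes. Thus $\lambda^a[\omega_0]^{k-a}$ has degree zero on the limit cycle for $1\leq a\leq k$. On $\pi^{-1}(F)$, the class $\lambda$ is nef by (iv) and is ample on the fibres of $\pi$, so $\lambda+[\omega_0]$ is a K\"ahler class there. By nefness, each $\lambda^a[\omega_0]^{k-a}$ with $a\geq1$ has degree zero on $Z$ itself. Hence
$$\int_Z\pi^*\omega_0^k=\int_Z(\lambda+[\omega_0])^k>0,$$
and $Z$ dominates $F$.

The holomorphic one-form $\vartheta=d\pi\bmod\mathcal{S}$, with values in $\pi^*TM/\mathcal{S}$, vanishes on each $\widehat{F}_j$. Fix a Hermitian metric on this bundle and a K\"ahler form $\beta$ on $\Gr_k(TM)$. The semipositive form $i\vartheta\wedge\bar\vartheta\wedge\beta^{k-1}$ has integral zero over $\widehat{F}_j$, hence over $Z$. So $\vartheta$ vanishes on $Z$. At a general point $(x',\,P)$ of $Z$, this says that $T_{x'}F=d\pi(TZ)\subset P$. Thus $Z$ is the lift of $F$, as required.
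\end{proof}

The subbundle of Claim \ref{extend} defines a non-singular holomorphic foliation on $f^{-1}(U)$ for some neighbourhood $U$ of $y$, and $f$ is constant on its leaves. After shrinking $U$, every fibre over $U$ has dimension $k$. Such a fibre is a connected analytic set that is a union of leaves of the same dimension, so it is a single compact leaf. It lies in a limit of smooth fibres, so its volume is at most theirs. The real Chern classes of $TM$ vanish on $F$ by (iv). Lemma \ref{reeb} therefore shows that the projection to the leaf space is Seifert at $F$. The induced map from the leaf space to $U$ is a holomorphic bijection, hence an isomorphism because $U$ is normal. This proves (i).

The last assertion of Theorem \ref{thmB} follows from the equivalence of (ii) and (iii) and the compactness of $Y$.\qed

\begin{thebibliography}{CFG92}

\bibitem[Bai57]{Bai}
W.~L. Baily, \emph{On the imbedding of $V$-manifolds in projective space}, Amer. J. Math. \textbf{79} (1957).

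\bibitem[BGP92]{BGP}
Yu. Burago, M.~Gromov, and G.~Perelman, \emph{A.~D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992).

\bibitem[Bis64]{Bis}
E.~Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. \textbf{11} (1964).

\bibitem[CCD22]{CCD}
C.~Cifarelli, R.~J. Conlon, and A.~Deruelle, \emph{On finite time Type I singularities of the K\"ahler-Ricci flow on compact K\"ahler surfaces}, arXiv preprint (2022).

\bibitem[CFG92]{CFG}
J.~Cheeger, K.~Fukaya, and M.~Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[DPS94]{DPS}
J.-P. Demailly, T.~Peternell, and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[Eps76]{Eps}
D.~B.~A. Epstein, \emph{Foliations with all leaves compact}, Ann. Inst. Fourier \textbf{26} (1976).

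\bibitem[Fuk88]{Fuk}
K.~Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. \textbf{28} (1988).

\bibitem[FZ15]{FZ15}
F.~T.-H. Fong and Zhou Zhang, \emph{The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity}, J. Reine Angew. Math. \textbf{703} (2015).

\bibitem[FZ20]{FZ20}
F.~T.-H. Fong and Yashan Zhang, \emph{Local curvature estimates of long-time solutions to the K\"ahler-Ricci flow}, Adv. Math. \textbf{375} (2020).

\bibitem[GT24]{GT}
V.~Guedj and T.~D. T\^o, \emph{K\"ahler families of Green's functions}, arXiv:2405.17232 (2024).

\bibitem[GTZ13]{GTZ}
M.~Gross, V.~Tosatti, and Yuguang Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. \textbf{162} (2013).

\bibitem[Ham95]{Ham}
R.~Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry, vol.~II, International Press, 1995.

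\bibitem[Han57]{Hano}
J.~Hano, \emph{On Kaehlerian homogeneous spaces of unimodular Lie groups}, Amer. J. Math. \textbf{79} (1957).

\bibitem[HT15]{HT}
H.-J. Hein and V.~Tosatti, \emph{Remarks on the collapsing of torus fibered Calabi-Yau manifolds}, Bull. Lond. Math. Soc. \textbf{47} (2015).

\bibitem[Lot10]{Lott}
J.~Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[Ope26]{OAI}
OpenAI, \emph{Log abundance in characteristic zero}, preprint, github.com/openai/math (2026).

\bibitem[ST16]{ST}
J.~Song and G.~Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. \textbf{138} (2016).

\bibitem[SW12]{SW}
M.~Sherman and B.~Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. \textbf{257} (2012).

\bibitem[TZ06]{TiZ}
G.~Tian and Zhou Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B \textbf{27} (2006).

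\bibitem[TZ15]{TZ}
V.~Tosatti and Yuguang Zhang, \emph{Infinite-time singularities of the K\"ahler-Ricci flow}, Geom. Topol. \textbf{19} (2015).

\bibitem[WZ25]{WZ}
H.~Wondo and Zhou Zhang, \emph{Independence of singularity type for numerically effective K\"ahler-Ricci flows}, Geom. Topol. \textbf{29} (2025).

\bibitem[Yau78]{Yau}
S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation.~I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\bibitem[Zha18]{Zha18}
Yashan Zhang, \emph{Infinite-time singularity type of the K\"ahler-Ricci flow II}, arXiv:1809.01305 (2018).

\bibitem[Zha26]{Zha26}
Yashan Zhang, \emph{Compact K\"ahler manifolds with a type-III solution to the K\"ahler-Ricci flow}, arXiv:2611.40611 (2026).

\end{thebibliography}

\end{document}
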